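\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ls}{\operatorname{ls}}

\begin{document}

\title{\bf Two-transitive groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\em We remove local compactness from the classification of 2-transitive groups, in the case of smooth actions. A closed 2-transitive group of diffeomorphisms of a connected manifold of dimension at least two is either one of the Lie groups in Tits' list, or $k$-transitive for every $k$.}
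\end{abstract}

The 2-transitive Lie groups were determined by Tits \cite{Ti}, and Kramer \cite{Kr} gave a new and complete proof. Their theorem says that a locally compact, $\sigma$-compact group $G$ acting effectively and 2-transitively on a locally compact, not totally disconnected space $X$ is a Lie group. Either $X$ is a sphere or a projective space and $G^\circ$ is simple, or $X=\RR^n$ and $G=G_x\ltimes\RR^n$, and in both cases the possibilities for $G^\circ$ are listed. We call these Lie transformation groups the \emph{Tits groups}.

Local compactness excludes many natural examples, such as the groups of volume preserving, symplectic or contact diffeomorphisms. These are \emph{highly transitive}, i.e.\ $k$-transitive for all $k$, see Michor--Vizman \cite{MV}. So are many automorphism groups of affine varieties \cite{AFKKZ,AA}. The proofs start from an explicit supply of vector fields.

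Less is known about a group of which one only assumes some transitivity. Giblin and Markovic \cite{GM} classified the closed transitive groups of circle homeomorphisms which contain a nonconstant path. In higher dimensions, Whittaker \cite{Wh} showed that a group of homeomorphisms properly containing the affine or the projective group is 3-transitive. Lakatos and Tal \cite{LT} showed that a proper extension of the M\"obius group by orientation preserving $C^1$-diffeomorphisms of $\mathbb S^2$ is 4-transitive.

We prove that for smooth actions nothing lies between the Tits groups and the highly transitive ones. \emph{Throughout, $X$ is a connected $C^\infty$-manifold without boundary, compact or not, of dimension $n\geq2$.} The group $\Diff(X)$ carries the topology of uniform convergence of all derivatives on compact sets, and $X^{(k)}$ is the space of $k$-tuples of distinct points.

\medskip\noindent
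\textbf{Theorem A}
{\em Let $G\leq\Diff(X)$ be closed and 2-transitive. Then either $G$ is a Lie group, and hence a Tits group, or $G$ is highly transitive.}

\smallskip\noindent
We do not assume that $G$ contains a flow, or even a nonconstant path. Together with the list in \cite{Kr}, the theorem gives the exact degree of transitivity which forces high transitivity.

\medskip\noindent
\textbf{Theorem B}
{\em A closed subgroup $G\leq\Diff(X)$ is highly transitive in each of the following cases.

(a) $G$ is 4-transitive.

(b) $G$ is 3-transitive, and is not the M\"obius group of a sphere or its identity component.

(c) $G$ is 2-transitive, and $X$ is not diffeomorphic to $\RR^n$, to a sphere, or to a real, complex, quaternionic or octonionic projective space.}

\smallskip\noindent
The Tits groups show that none of these bounds can be lowered. The last result needs no topological hypothesis on the group.

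\medskip\noindent
\textbf{Theorem C}
{\em Let $G\leq\Diff(X)$ be any 2-transitive subgroup which is not contained in a Tits group. Then every $G$-orbit in $X^{(k)}$ is dense, for every $k$. If $G$ contains a nonconstant smooth path, then $G$ is highly transitive.}

\smallskip\noindent
In particular, the M\"obius group of $\mathbb S^n$ and any one nonconformal diffeomorphism generate a highly transitive group. For $C^\infty$-maps, this extends the result of \cite{LT} to all $n\geq2$ and all $k$.

In \cite{Kr} smoothness is a conclusion, whereas here it is a hypothesis. We do not settle the analogue of Theorem A for closed groups of homeomorphisms, and we do not treat dimension one.

\medskip\noindent
\textbf{Outline of the proof.}

In Section 2 we attach to $G$ a primitive Lie algebra $L$ of formal vector fields. The smoothness which this requires comes from the theorem of Repov\v s--Skopenkov--\v S\v cepin and Wilkinson on homogeneous subsets. If $L$ has finite dimension, then $G$ is a Lie group (Section 3). Otherwise $L$ appears in Cartan's list, and the jets of $G$ at two distinct points are infinitesimally independent.

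Section 4 turns this into a statement about actual elements of $G$. It combines the iterated commutators of Zassenhaus and Ghys \cite{Gh} with successive approximation in the manner of Solovay and Kitaev \cite{DN}. In Section 5 we use commutators of these elements to move one point while finitely many others stay almost fixed. This imitates the classical trick with permutations whose supports meet in one point. Section 6 derives Theorems B and C.

\section{Preliminaries}

We put $[a,b]=a^{-1}b^{-1}ab$. \emph{Small} elements of a topological group are those in a sufficiently small identity neighborhood. Fix a proper embedding $\iota$ of $X$ into a euclidean space. For $K\subseteq X$ compact and $s\geq1$, let $\|g\|_{s,K}$ be the $C^s$-norm of $\iota g-\iota$ on $K$. The sets $\{\|g\|_{s,K}<\eps\}$ form a basis at the identity of the Polish group $\Diff(X)$.

The chain rule and the identity $\iota ab-\iota=(\iota a-\iota)b+(\iota b-\iota)$ give the following. For each $s,K$ and each $e\in\Diff(X)$ there are $K'$ and $C$ such that, for all $m$,
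\begin{equation}\label{prod}
\|g_1\cdots g_m\|_{s,K}\leq C\sum_i\|g_i\|_{s,K'},\qquad
\|eg^{\pm1}e^{-1}\|_{s,K}\leq C\|g\|_{s,K'},
\end{equation}
whenever the right-hand sides are small enough.

\begin{Lem}\label{entropy}
Let $\mathcal C\subseteq\Diff(X)$ be compact. There are partitions of $\mathcal C$ into $4^{o(T)}$ classes, for $T=1,2,\dots$, with the following property. For all $s,K$, once $T$ is large, $\|a^{-1}b\|_{s,K}\leq T^{-2}$ whenever $a,b$ are in the same class.
\end{Lem}
\begin{proof}
Fix $s,K$, and cover $K$ by a grid of mesh $T^{-1/(2n)}$. At each grid point, record the Taylor polynomial of order $s+6n$ of $\iota a$ with precision $T^{-3}$. There are $\exp(O(T^{1/2}\log T))$ records, and equal records imply $\|a^{-1}b\|_{s,K}=O(T^{-3})$. Now let $s$ and $K$ grow slowly with $T$.
\end{proof}

By Effros' theorem \cite{Ef}, if a Polish group acts continuously and transitively on a manifold, then the evaluation maps $g\mapsto gp$ are open. Hence every compact subset of the manifold is the image of a compact subset of the group \cite[IX \S2.10]{Bo}. We also need a standard converse.

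\begin{Lem}\label{open}
Let a Polish group $G$ act continuously on a metric space. Suppose that $\overline{Up}$ is a neighborhood of $p$, for all points $p$ and all identity neighborhoods $U$. Then all orbits are open.
\end{Lem}
\begin{proof}
Let $q\in\overline{Gp}$. Call open sets $A,B\subseteq G$ linked if $\overline{Ap}\cap\overline{Bq}$ has an interior point. The pair $G,G$ is linked. If $A,B$ are linked, then some $ap$ with $a\in A$ is such an interior point. By hypothesis we may then replace $A$ by any open neighborhood of $a$. The same holds for $B$. Shrinking $A$ and $B$ alternately with respect to a complete metric, we find $a,b$ with $ap=bq$. So the orbits are closed, and hence open by hypothesis.
\end{proof}

\begin{Lem}\label{smooth}
Let $\sigma$ be a continuous section of a smooth submersion $\Sigma\to O$. Suppose that the germs of $\sigma(O)$ at any two of its points correspond under a local diffeomorphism of $\Sigma$ which covers a local diffeomorphism of $O$. Then $\sigma$ is smooth.
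\end{Lem}
\begin{proof}
A locally compact subset of a manifold, whose germs at any two points correspond under an ambient local diffeomorphism, is a smooth submanifold. See \cite{RSS} for class $C^1$ and \cite[Theorem B]{Wi} for higher regularity. The projection $\sigma(O)\to O$ is a homeomorphism of constant rank, hence a diffeomorphism.
\end{proof}

In particular, let $G\leq\Diff(X)$ be closed and transitive. A $G$-invariant section of a bundle associated to a frame bundle of $X$ is continuous by Effros' theorem, and thus smooth.

Let $\rho:H\to Q$ be a continuous homomorphism from a topological group to a Lie group. The linear span of $\log\rho(U)$ is the same for all small identity neighborhoods $U$. We call it the \emph{local span} $\ls(\rho)$. It vanishes if and only if $\rho$ is trivial near $1$, and $\ls(\varphi\rho)=d\varphi(\ls(\rho))$ for a homomorphism $\varphi$ of Lie groups. A subspace of a $Q$-module which is invariant under $\rho(H)$ is invariant under $\ls(\rho)$. If $H_1\unlhd H$, then $\ls(\rho|H_1)$ is invariant under $\Ad\rho(H)$. Therefore $\ls(\rho)$ is a Lie algebra, and $\ls(\rho|H_1)$ is an ideal in it.

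\section{The Lie algebra of a two-transitive group}

\emph{In Sections 2, 3 and 5, $G$ is a closed 2-transitive subgroup of $\Diff(X)$.}

Let $W$ be the Lie algebra of formal vector fields at $0\in\RR^n$, and let $W_r$ consist of those with zero $r$-jet. A subalgebra is \emph{transitive} if it maps onto $W/W_0=\RR^n$. A transitive algebra has no nonzero ideal inside $W_0$, since brackets can be used to lower the order of vanishing.

Let $F^r\to X$ be the bundle of $r$-frames. Its structure group $J^r$ has Lie algebra $W_0/W_r$. An $(r+1)$-frame identifies $W/W_r$ with the tangent space of $F^r$ at the underlying $r$-frame. This defines the canonical 1-form $\theta^r$ on $F^{r+1}$, with values in $W/W_r$. It is invariant under $\Diff(X)$ and transforms by $\Ad$ under $J^{r+1}$. With the appropriate sign of the bracket, it satisfies the structure equation \cite{Ko,GS}
\begin{equation}\label{MC}
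d\theta^{r-1}=-\tfrac12[\theta^r,\theta^r]\pmod{W_{r-1}}.
\end{equation}

Let $q$ be a point $x$ or a pair $(x,y)\in X^{(2)}$. In the second case, we use the same letters for $F^r\times F^r$, $W\times W$ and so on. Choose compatible frames $u^r$ over $q$, and define $j^r:G_q\to J^r$ by $hu^r=u^rj^r(h)$. Put $\fz^r=\ls(j^r)$, and let $Z^r\leq J^r$ be the corresponding connected Lie subgroup.

\begin{Prop}\label{algebra}
For small identity neighborhoods $U\subseteq G$ and $V\subseteq Z^r$, the germ $P^r$ of $Uu^rV$ at $u^r$ is a smooth submanifold, independent of $U$ and $V$. There is a closed transitive subalgebra $L_q\subseteq W$ whose image $L^r$ in $W/W_r$ has the following properties.

(a) $\theta^r$ maps each tangent space of $P^{r+1}$ onto $L^r$.

(b) $L^r$ is invariant under $j^{r+1}(G_q)$, and $L^r\cap(W_0/W_r)=\fz^r$.
\end{Prop}
\begin{proof}
The $Z^r$-orbits form a $G$-invariant foliation of $F^r$. Let $\pi$ be the projection of a foliation chart at $u^r$ to its space of plaques. For $h\in U$ put $\sigma(hq)=\pi(hu^r)$. This is well defined if $U$ is small, since $hq=h'q$ implies that $\log j^r(h^{-1}h')$ is a small element of $\fz^r$. By Effros' theorem, $\sigma$ is a continuous section over an open set, and its germ does not depend on $U$. Each $h\in U$ carries the germ of the section at $q$ to its germ at $hq$. So $\sigma$ is smooth by Lemma \ref{smooth}, and $P^r$ is the preimage of this section under $\pi$.

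Let $L^r$ be the image under $\theta^r$ of the tangent space of $P^{r+1}$ at $u^{r+1}$. Since $\fz^{r+1}$ maps onto $\fz^r$, the map $P^{r+1}\to P^r$ is a submersion. Thus $L^r$ maps onto $W/W_0$ with kernel $\fz^r$, and $L^{r+1}$ maps onto $L^r$.

An element $a\in G_q$ normalizes $G$ and $\fz^{r+1}$, whence $aP^{r+1}=P^{r+1}j^{r+1}(a)$ as germs. So $L^r$ is invariant under $j^{r+1}(a)$, and consequently under $Z^{r+1}$. Every point of $P^{r+1}$ is of the form $hu^{r+1}z$, and (a) follows. Restricting \eqref{MC} to $P^{r+1}$ gives $[L^r,L^r]\subseteq L^{r-1}$. We put $L_q=\varprojlim L^r$.
\end{proof}

We write $L=L_x$. Up to a change of frame, this does not depend on $x$.

\begin{Lem}\label{primitive}
The subalgebra $L\cap W_0$ is maximal in $L$.
\end{Lem}
\begin{proof}
An intermediate subalgebra consists of all elements of $L$ with value in some $\fz^1$-invariant subspace $D'$, where $0\neq D'\neq\RR^n$. The frames in $P^1$ carry $D'$ to a distribution on a neighborhood of $x$, and the small elements of $G$ preserve it. Its pullback to $P^2$ is given by $\theta^0\in D'$, so it is involutive by \eqref{MC}.

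Choose $y\neq x$ close to $x$ in the plaque through $x$. Small elements of $G_x$ keep $y$ in this plaque. This contradicts Effros' theorem for the action of $G_x$ on $X\setminus\{x\}$.
\end{proof}

\begin{Prop}\label{ideal}
If $L$ has infinite dimension, then $I=\{\xi\mid(\xi,0)\in L_{x,y}\}$ is a nonzero closed ideal of $L_x$.
\end{Prop}
\begin{proof}
Clearly $L_{x,y}\subseteq L_x\times L_y$. We first show that its first projection $\tilde L$ is all of $L_x$. By \ref{algebra}(a), the first projection of the manifold $P^r$ belonging to $(x,y)$ has constant rank. Its image is a germ of a submanifold whose tangent spaces correspond to $\tilde L^r$. The fibre of this image over $x$ is therefore a piece of an orbit of the Lie algebra $\mathfrak q=\tilde L^r\cap(W_0/W_r)$. The fibre contains the translates of the base frame by all small $h\in G_x$, so $\log j^r(h)\in\mathfrak q$ for these $h$. By \ref{algebra}(b), $\tilde L=L_x$. Hence $I$ is a closed ideal.

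Suppose that $I=0$. Then the second projection is injective on $L_{x,y}$, hence a homeomorphism onto its image by linear compactness. Let $A$ and $B$ be the subalgebras of $L_{x,y}$ which vanish at $x$ and at $y$, respectively. Since $A$ is open, it contains $N=\{(\xi,\eta)\in L_{x,y}\mid\eta\in W_r\}$ for some $r$. Moreover, $N$ is an ideal of $B$, and $L_{x,y}=A+B$ by transitivity.

By the Poincar\'e--Birkhoff--Witt theorem, the ideal generated by $N$ is
\[
\mathcal U(A)\,\mathcal U(B)N=\mathcal U(A)N\subseteq A,
\]
where $\mathcal U$ denotes the enveloping algebra. Its first projection is an ideal of $L_x$ inside $W_0$, hence zero. But $N$ has finite codimension, so $L_x$ has finite dimension.
\end{proof}

\section{The case when $L$ has finite dimension}

\begin{Prop}\label{finite}
If $L$ has finite dimension, then $G$ is a Lie group.
\end{Prop}
\begin{proof}
Choose $r$ with $L\cap W_{r-1}=0$, and let $Q\leq J^{r+1}$ be the stabilizer of $L^r$. This is a real algebraic group which contains $j^{r+1}(G_x)$. By Lemma \ref{smooth}, $P=Gu^{r+1}Q$ is a smooth principal $Q$-subbundle of $F^{r+1}$. It has finitely many components.

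The kernel of $\theta^r$ consists of the vertical vectors given by $W_r/W_{r+1}$. If $\zeta\in W_r$ represents an element of the Lie algebra of $Q$, then
\[
[\zeta,L]\subseteq(L+W_r)\cap W_{r-1}=W_r,
\]
so $\zeta\in W_{r+1}$ by transitivity. Hence $|\theta^r|^2$ is a $G$-invariant Riemannian metric on $P$. By the Myers--Steenrod theorem, the isometries of $P$ commuting with $Q$ form a Lie group, which acts smoothly on $P/Q=X$. Its effective quotient contains $G$ as a closed subgroup.
\end{proof}

\section{Digression: homomorphisms to simple Lie groups}

The result of this section does not involve transitivity.

\begin{Thm}\label{key}
Let $H\leq\Diff(X)$ be closed, and let $\rho:H\to Q$ be a continuous homomorphism to a Lie group with simple Lie algebra $\fs$. If $\ls(\rho)=\fs$, then $\rho$ is open.
\end{Thm}

Write $\lambda(h)=\log\rho(h)$ when $\rho(h)$ is near $1$, and fix a norm on $\fs$. Then
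\begin{equation}\label{BCH}
\lambda([a,b])=[\lambda(a),\lambda(b)]+O\bigl(|\lambda(a)|\,|\lambda(b)|\,(|\lambda(a)|+|\lambda(b)|)\bigr).
\end{equation}
The group $\rho(H)$ acts irreducibly on $\fs$. By compactness of the unit sphere, there are a finite set $\Omega\subseteq H$ and $c>0$ such that, for each $\xi\in\fs$, the convex hull of the vectors $\pm\Ad\rho(e)\xi$, $e\in\Omega$, contains the ball of radius $c|\xi|$.

\begin{Lem}\label{scales}
Given $s,K$, there is a constant $\kappa$ with the following property. For every sufficiently small $\delta>0$ there exists $h\in H$ with $\delta\leq|\lambda(h)|\leq\kappa\delta$ and $\|h\|_{s,K}\leq(\log1/\delta)^{-2}$.
\end{Lem}
\begin{proof}
Choose a very small $g\in H$ with $\lambda(g)\neq0$, and put
\[
\Sigma_0=\{ege^{-1}\mid e\in\Omega\},\qquad\Sigma_{j+1}=\{[a,b]\mid a,b\in\Sigma_j\}.
\]
We proceed in three steps.

(1) \emph{The size of $\lambda(\Sigma_j)$.}
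Let $u_j$ be the maximum of $|\lambda|$ on $\Sigma_j$, and let $l_j$ be the radius of the largest ball about $0$ in the convex hull of $\pm\lambda(\Sigma_j)$. By \eqref{BCH}, and because $\fs=[\fs,\fs]$, there are constants $c,C$ independent of $g$ with
\[
l_0\geq cu_0,\qquad u_{j+1}\leq Cu_j^2,\qquad l_{j+1}\geq cl_j^2-Cu_j^3.
\]
Put $C_0=\max(1,2C^{5/4}/c)$. If $u_0$ is small, induction gives
\[
l_j\geq C_0u_j^{5/4}\quad\text{and}\quad u_j^3\leq u_{j+1}\leq u_j^{3/2}.
\]
Suppose that $0<|\lambda(h)|\leq u_i$. As $\fs$ has trivial center, the maximum of $|[\lambda(a),\lambda(h)]|$ over $a\in\Sigma_i$ is at least a constant times $l_i|\lambda(h)|$. By \eqref{BCH}, some $a\in\Sigma_i$ satisfies
\begin{equation}\label{step}
u_i^2\,|\lambda(h)|\leq|\lambda([a,h])|\leq u_i^{1/2}\,|\lambda(h)|.
\end{equation}

(2) \emph{Reaching the scale $\delta$.}
Let $u_{j+1}<\delta\leq u_j$. Start with $h\in\Sigma_j$ such that $|\lambda(h)|=u_j$, and put $R=\delta/|\lambda(h)|$. As long as $R\leq u_0^2$, take the largest $i$ with $R\leq u_i^2$, and replace $h$ by the commutator in \eqref{step}. This is allowed, since $R>u_{j+1}$ forces $i\leq j$. The new $R$ lies between $Ru_i^{-1/2}$ and $1$.

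Whenever the index $i$ is used, $u_i^6<R\leq u_i^2$. So each index is used at most eight times. After at most $8(j+1)$ steps we have $\delta\leq|\lambda(h)|\leq u_0^{-2}\delta$.

(3) \emph{The norm of $h$.}
Put $N=4s$. Let $\hat X$ be the double of a compact domain in $X$ which contains a neighborhood of $K$. Using the exponential map and a cut-off function, we find for each $a\in\Sigma_0$ a diffeomorphism $\hat a$ of $\hat X$ such that $\hat a^{\pm1}=a^{\pm1}$ on a fixed neighborhood of $K$, and $\|\hat a\|_N\leq\beta$. Here the norms are taken over all of $\hat X$, and $\beta>0$ is as small as we like if $g$ is small enough. For a word $w$ in $\Sigma_0$, let $\hat w$ be the same word in the $\hat a$.

For diffeomorphisms $a,b$ of $\hat X$ in a fixed $C^1$-neighborhood of the identity,
\begin{gather*}
\|[a,b]\|_N\leq C(\|a\|_N+\|b\|_N),\qquad
\|a\|_t\leq C\|a\|_0^{1-t/N}\|a\|_N^{t/N},\\
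\|[a,b]\|_0\leq C(\|a\|_1\|b\|_0+\|a\|_0\|b\|_1),\qquad
\|[a,b]\|_0\leq C\|b\|_0.
\end{gather*}
The first line consists of the tame estimates for composition and inversion, and the interpolation inequality \cite[Appendix A]{Ho}. The second line follows from the mean value theorem.

Put $\beta_j=\beta^{(3/2)^j}$. For small $\beta$, induction shows that all $a\in\Sigma_j$ satisfy
\[
\|\hat a\|_0\leq\beta_j,\qquad\|\hat a\|_N\leq C_1^j,\qquad\|\hat a\|_1\leq CC_1^{j/4}\beta_j^{3/4}.
\]
Indeed, the last bound comes from interpolation. It keeps $\hat a$ in the given $C^1$-neighborhood, and it bounds the next commutators in $C^0$ by $2C^2C_1^{j/4}\beta_j^{7/4}\leq\beta_{j+1}$.

Each of the $O(j)$ steps in (2) multiplies the $C^0$- and $C^N$-bounds by a constant. So for large $j$, all elements $h$ occurring there satisfy $\|\hat h\|_0\leq C_2^j\beta_j$ and $\|\hat h\|_N\leq C_2^j$. By interpolation they remain $C^1$-small, and $\|\hat h\|_s\leq C_3^j\beta_j^{3/4}$. Since $\log1/\delta\leq3^{j+1}\log1/u_0$, this is at most $(\log1/\delta)^{-2}$ for small $\delta$.

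Finally, forming a commutator shrinks the neighborhood of $K$ on which $w^{\pm1}=\hat w^{\pm1}$ by at most four times the larger displacement of the two entries. The total loss is $O(\sum_i\beta_i+jC_2^j\beta_j)$, which is less than the initial margin for small $\beta$ and large $j$. Thus $h=\hat h$ near $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix $s,K$, and apply Lemma \ref{scales} with a larger compact set, as required by \eqref{prod}. Let $\eps>0$ be a small constant. For small $\xi\in\fs$ we get $h$ with $\eps|\xi|/\kappa\leq|\lambda(h)|\leq\eps|\xi|$. Write $\xi=\sum_{e\in\Omega}t_e\Ad\rho(e)\lambda(h)$, with coefficients bounded independently of $\xi$. Rounding the $t_e$ to integers $m_e$ changes the sum by at most $|\xi|/4$. Hence $f=\prod_e(ehe^{-1})^{m_e}$ satisfies
\[
\rho(f)^{-1}\exp\xi=\exp\xi',\qquad|\xi'|\leq|\xi|/2,\qquad\|f\|_{s,K}=O\bigl((\log1/|\xi|)^{-2}\bigr).
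\]
We repeat this with $\xi'$, and so on. The sum of the norms of the resulting elements tends to $0$ with $\xi$. By \eqref{prod}, $\overline{\rho(U)}$ is a neighborhood of $1$ for every identity neighborhood $U\subseteq H$. Lemma \ref{open} shows that $\rho(H)$ is open, and so $\rho$ is open by Effros' theorem.
\end{proof}

\section{The case when $L$ has infinite dimension}

By Lemma \ref{primitive}, the following classification applies to $L$. It is due to Cartan \cite{Ca}; for the real case see Shnider \cite{Sh} and Morimoto--Tanaka \cite{MT}.

\begin{Thm}
Let $L\subseteq W$ be a closed transitive subalgebra of infinite dimension in which $L\cap W_0$ is maximal. In suitable formal coordinates, $\RR^n=\FF^d$ with $\FF=\RR$ or $\CC$, and $L$ is one of the following algebras of formal vector fields over $\FF$:

(a) all vector fields;

(b) the fields whose Lie derivative multiplies the standard volume form, or the standard symplectic form, by a constant in a given real subspace of $\FF$;

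(c) the contact fields.

\noindent
In each case, every nonzero closed ideal contains $[L,L]$.
\end{Thm}

Suppose that $d=1$. Then $X$ is a surface and $\fz^1=\CC$. Since $G_x$ normalizes $\fz^1$, the group $G$ preserves a conformal structure, which is smooth by Lemma \ref{smooth}. The conformal automorphisms of a surface form a Lie group, and hence so does $G$. \emph{From now on we assume that $d\geq2$.}

Let $D$ be the contact hyperplane in case (c), and $D=\FF^d$ otherwise. Let $S$ be the symplectic group of $D$ in the symplectic and contact cases, and the special linear group of $D$ over $\FF$ otherwise. Its Lie algebra $\fs$ is simple, acts irreducibly on $D$, and contains an element $Y$ which is invertible on $D$. We take $Y$ of small norm. The following facts can be read off from the list.
\begin{itemize}
\item $D$ is the only irreducible $\fz^1$-submodule of $\RR^n$, and $\fz^1$ acts on $\RR^n/D$ by $\FF$-scalars.
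\item The algebras induced on $D$ by $L\cap W_0$ and by $[L,L]\cap W_0$ lie between $\fs$ and $\fs\oplus\FF$. The kernel of the resulting action of $\fz^r$ on $\fs$ is solvable.
\item The brackets of elements of $L$ with values in $D$ span $\RR^n/D$.
\end{itemize}
As $G_x$ normalizes $L$, it preserves $D$ and $S$. So $D$ extends to a smooth $G$-invariant distribution $z\mapsto D_z$ on $X$. By \eqref{MC}, its Levi form $\bigwedge^2D_z\to\mathrm T_zX/D_z$ is onto.

\begin{Prop}\label{flat}
Let $x\neq y$ and $r\geq1$. Let $H(x,y,r)$ be the group of all $h\in G_{x,y}$ which have the same $r$-jet at $y$ as the identity, and whose derivative at $x$ acts on $D_x$ by an element of $S$ and trivially on $\mathrm T_xX/D_x$. Then $H(x,y,r)\to S$ is open and surjective.
\end{Prop}
\begin{proof}
The derivatives at $x$ and $y$ give homomorphisms $\rho_x,\rho_y:G_{x,y}\to\operatorname{Aut}(\fs)$. By Proposition \ref{ideal}, $L_{x,y}$ contains $[L_x,L_x]\times[L_y,L_y]$. Hence $\ls(\rho_x,\rho_y)=\fs\times\fs$, and $\rho_y$ is open by Theorem \ref{key}.

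Let $H_1=\ker\rho_y$. If $\rho_x$ were trivial near $1$ in $H_1$, then $\rho_x=\varphi\rho_y$ near $1$ in $G_{x,y}$, for a continuous local homomorphism $\varphi$. Then $\ls(\rho_x,\rho_y)$ would be the graph of $d\varphi$. So the ideal $\ls(\rho_x|H_1)$ is nonzero, and $\rho_x|H_1$ is open by Theorem \ref{key}.

The $r$-jets at $y$ of the small elements of $H_1$ lie in a connected solvable group. So for some $i\geq1$, the $i$-th derived word in small elements of $H_1$ always has trivial $r$-jet at $y$. Being a commutator of small elements, it also satisfies the conditions at $x$. Since $\rho_x|H_1$ is open and $\fs$ is perfect, there are arbitrarily small words of this kind on which $\rho_x$ is nontrivial.

Now $H(x,y,r)$ is closed and normal in $G_{x,y}$, so the local span of $H(x,y,r)\to S$ is a nonzero ideal of $\fs$. We apply Theorem \ref{key} once more, and note that $S$ is connected.
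\end{proof}

Call a sequence $(g_T)$ in $G$ \emph{admissible} if $\|g_T\|_{s,K}=O(T^{-2})$ as $T\to\infty$, for all $s,K$. By \eqref{prod}, the admissible sequences form a group which is normalized by $G$. Below, all implied constants are independent of $T$, and $\asymp$ means equality up to bounded factors.

\begin{Lem}\label{pigeon}
Let $a_\tau$, $\tau\in[0,1]$, be elements of a compact subset of $G$. Let $\Pi\subseteq X$ have $m\geq1$ points, let $\eta>0$, and put $c=\eta/(4nm)$. For large $T$, all but at most $\eta T$ of the integers $t\in[1,T]$ can be called \emph{good} in such a way that the following holds. For any choice of good numbers $t=t(T)$, there is an admissible sequence $g_T=a_\tau^{-1}a_{\tau'}$ with $|\tau-\tau'|\asymp4^{-t}$ which moves the points of $\Pi$ by $O(4^{-cT})$.
\end{Lem}
\begin{proof}
Consider the $4^T$ multiples $\tau$ of $4^{-T}$ in $[0,1)$. Sort them by the class of $a_\tau$ in Lemma \ref{entropy}, and by the positions of the points $a_\tau y$, $y\in\Pi$, with precision $4^{-cT}$. There are at most $4^{\eta T/2}$ boxes, so some box $B$ has at least $4^{T-\eta T/2}$ elements.

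Call $t$ good if $4^{-t}\leq|\tau-\tau'|\leq4^{1-t}$ for some $\tau,\tau'\in B$. If $t$ is not good, then each 4-adic interval of length $4^{1-t}$ has at most two quarters which meet $B$. If this happens for $b$ values of $t$, then $|B|\leq4^{T-b/2}$. Thus $b\leq\eta T$.
\end{proof}

We use coordinates centered at a point $x$, and write $\RR^n=D\oplus E$ with $D=D_x$. Near $0$, the space $D_z$ is the graph of a linear map $B_z:D\to E$, and $B_0=0$. The components of a vector $w$ are denoted by $w_D$ and $w_E$.

Let $g=g_T$ be admissible, and put $w=g(0)$. Let $h$ range over a compact subset of $G_x$ which acts trivially on $\mathrm T_xX/D_x$, and put $A=dh(0)$. By Taylor's formula, the point $w'=[g,h](0)=g^{-1}h^{-1}(w)$ is
\[
w'=d(g^{-1})(w)\,(A^{-1}-1)w+O(|w|^2).
\]
Here $(A^{-1}-1)w\in D$, and $d(g^{-1})(w)=1+o(1)$ maps $D_w$ onto $D$. With $v=(A^{-1}-1)w_D$, we obtain
\begin{equation}\label{comm}
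w'_E=O(|w|^2),\qquad w'_D=v+o(|v|)+O(|w_E|+|w|^2).
\end{equation}

\begin{Prop}\label{move}
Let $\Pi\subseteq X\setminus\{x\}$ be finite. There is an admissible sequence $(g_T)$ which moves the points of $\Pi$ by $O(4^{-3T})$, such that $w=g_T(0)$ satisfies $|w|\asymp4^{-T}$ and $w_E=o(4^{-T})$.
\end{Prop}
\begin{proof}
We may assume that $\Pi=\{y_1,\dots,y_m\}$ with $m\geq1$. Put $\eta=1/(5m+5)$, let $c$ be as in Lemma \ref{pigeon}, and choose $r\geq3/c$. Note that $c$ does not depend on $r$.

We apply that lemma to $m+1$ families, each of which can be chosen inside a compact set by the remark following Effros' theorem. In family $0$, we require $a_\tau x=\gamma(\tau)$, where $\gamma$ is an embedded smooth arc tangent to the distribution. In family $j\geq1$, we take $a_\tau\in H(x,y_j,r)$ acting on $D$ as $\exp(\tau Y)$, using Proposition \ref{flat}.

For $1\leq j<m$, choose $t_j\leq\eta T+1$ which is good for family $j$. Then choose $t_m\leq2\eta T+1$ which is good for family $m$, such that $t_0=T-t_1-\dots-t_m$ is good for family $0$. This is possible because at most $2\eta T$ values of $t_m$ are excluded. For large $T$ we have $t_0\geq3T/4$. Let $h_0,\dots,h_m$ be the resulting admissible sequences, and put
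\[
f_0=h_0,\qquad f_j=[f_{j-1},h_j],\qquad g_T=f_m.
\]

The point $f_0(0)=a_\tau^{-1}\gamma(\tau')$ lies on the curve $a_\tau^{-1}\gamma$. This curve is tangent to $D$ at $0$, its $C^2$-norm is bounded, and its speed is bounded below. So $|f_0(0)|\asymp4^{-t_0}$ and $f_0(0)_E=O(4^{-2t_0})$. For $A=dh_j(0)$ with $j\geq1$, the invertibility of $Y$ gives $|(A^{-1}-1)v|\asymp4^{-t_j}|v|$ for all $v\in D$. By \eqref{comm} and induction,
\[
|f_j(0)|\asymp4^{-t_0-\dots-t_j}\quad\text{and}\quad f_j(0)_E=O(4^{-3T/2}).
\]
For $j=m$ this is the assertion at $x$.

Now $g_T$ is a fixed word in the $h_i^{\pm1}$. These letters are uniformly Lipschitz near $y_j$, and they move $y_j$ by $O(4^{-cT})$. As we apply them one after the other, $y_j$ stays in a ball of radius $O(4^{-cT})$. On this ball, $h_j^{\pm1}$ differs from the identity by $O(4^{-crT})$, by Taylor's formula. Deleting $h_j$ from the word thus changes the image of $y_j$ by $O(4^{-3T})$, and it leaves the trivial word.
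\end{proof}

It remains to move the points in all directions, including those transverse to $D$.

\begin{Thm}\label{high}
The group $G$ is highly transitive.
\end{Thm}
\begin{proof}
Fix $p=(x_1,\dots,x_k)\in X^{(k)}$, and coordinates as above at each $x_i$.

(1) \emph{A nilpotent model.}
At one of these points, put $\mu(v,v')=(\partial_vB)_0\,v'$ for $v,v'\in D$. Make $D\oplus E$ into a group by
\[
(v,e)(v',e')=(v+v',\,e+e'+\mu(v,v')).
\]
Its commutator map $\mu(v,v')-\mu(v',v)$ is the Levi form, whose values span $E$. So a subgroup with dense projection to $D$ is dense. Put
\[
|z|_*=|z_D|+|z_E|^{1/2},\qquad\Delta_Tz=(4^Tz_D,\,4^{2T}z_E).
\]

Let $g=g_T$ be admissible, and suppose that $w=g(0)$ satisfies $|w|_*=O(4^{-T})$. For $z=O(4^{-T})$ we have $g(z)=w+dg(0)z+o(4^{-2T})$. Since $dg(0)=1+o(1)$ maps $D$ onto the graph of $B_w$,
\begin{align*}
g(z)_D&=w_D+z_D+o(4^{-T}),\\
g(z)_E&=w_E+z_E+\mu(w_D,z_D)+o(4^{-2T}+|z_E|).
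\end{align*}
Consequently, if one of $\Delta_Tz$ and $\Delta_Tg(z)$ is bounded, then so is the other, and
\begin{equation}\label{law}
\Delta_Tg(z)=(\Delta_Tw)(\Delta_Tz)+o(1).
\end{equation}

Let $\cN=\cN_1\times\dots\times\cN_k$ be the product of these groups at $x_1,\dots,x_k$. We extend $\Delta_T$ componentwise, and $|\cdot|_*$ as the maximum over the components. By \eqref{law}, the admissible sequences for which $\Delta_T(g_Tp)$ is bounded form a group $\Gamma$. For each free ultrafilter $\omega$ on the positive integers, we get a homomorphism
\[
\Phi:\Gamma\to\cN,\qquad\Phi(g)=\lim_\omega\Delta_T(g_Tp).
\]

(2) \emph{The image of $\Phi$ is dense.}
Let $x=x_i$. By Proposition \ref{flat}, there is a finite set $\Omega\subseteq G_x$, acting trivially on $\mathrm T_xX/D_x$, such that the operators $de(0)^{-1}-1$, $e\in\Omega$, on $D$ have the same linear span as all $A^{-1}-1$, $A\in S$. By irreducibility, they map each nonzero vector of $D$ to a spanning set.

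Apply Proposition \ref{move} to $\Pi=\{x_j,\,ex_j\mid j\neq i,\ e\in\Omega\}$. For each fixed integer $b\geq0$, the shifted sequence $(g_{T+b})$ is admissible. The limit $v_b=\lim_\omega4^Tg_{T+b}(0)$ is a nonzero vector in $D$, and $v_b\to0$ as $b\to\infty$.

For $e\in\Omega$, the sequence $[g_{T+b},e]$ is admissible, and it moves the points $x_j$, $j\neq i$, by $O(4^{-3T})$. By \eqref{comm} it belongs to $\Gamma$. Its image under $\Phi$ lies in $\cN_i$ and has $D$-component $(de(0)^{-1}-1)v_b$. So the projection of $\Phi(\Gamma)\cap\cN_i$ to $D$ is a subgroup containing arbitrarily small spanning sets. It is therefore dense, and $\Phi(\Gamma)\cap\cN_i$ is dense in $\cN_i$.

(3) \emph{Given $s,K$, the following holds for large $T$. If $q\in X^{(k)}$ is near $p$ and $|q|_*\leq4^{-T}$, then some $g\in G$ satisfies $\|g\|_{s,K}\leq T^{-3/2}$ and $|g^{-1}q|_*\leq4^{-T-1}$.}

Otherwise there are counterexamples $q_T$ for all $T$ in an infinite set. Choose $\omega$ containing this set, and let $\zeta=\lim_\omega\Delta_Tq_T$. By (2), there is $(g_T)\in\Gamma$ with $|\Phi(g)^{-1}\zeta|_*<1/4$. By \eqref{law}, $\Delta_T(g_T^{-1}q_T)$ converges to $\Phi(g)^{-1}\zeta$ along $\omega$. So for $\omega$-almost all $T$ the element $g_T$ has both required properties, a contradiction.

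(4) \emph{The orbits are open.}
Let $U$ be an identity neighborhood in $G$, so small that its elements are uniformly Lipschitz near $p$. Since $\sum T^{-3/2}<\infty$, we can use \eqref{prod} to choose $s,K$ and a large $T_0$ such that $g_{T_0}g_{T_0+1}\cdots g_T\in U$ whenever $\|g_t\|_{s,K}\leq t^{-3/2}$ for all $t$. If $|q|_*\leq4^{-T_0}$, then repeated use of (3) gives products $f_T\in U$ with $f_T^{-1}q\to p$. Thus $f_Tp\to q$, and $\overline{Up}$ is a neighborhood of $p$.

By Lemma \ref{open}, all orbits in $X^{(k)}$ are open. Since $n\geq2$, the space $X^{(k)}$ is connected, so there is only one orbit.
\end{proof}

Proposition \ref{finite}, the discussion of the case $d=1$, and Theorem \ref{high} together prove Theorem A.

\section{Degrees of transitivity, and groups which are not closed}

By \cite[3.3, 3.4 and 5.14]{Kr}, a Tits group acts on $\RR^n$, on a sphere or on a projective space. It is never 4-transitive, and it is 3-transitive only if it is the M\"obius group of a sphere or its identity component. Thus Theorem B follows from Theorem A.

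\begin{proof}[Proof of Theorem C]
The closure $\overline G$ is not a Tits group, so it is highly transitive by Theorem A. Hence all $G$-orbits in $X^{(k)}$ are dense.

Suppose that $G$ contains a nonconstant path $g_t$ which is smooth, in the sense that $(t,z)\mapsto g_t(z)$ is smooth. Let $V$ be the set of initial velocities of smooth paths in $G$ starting at $1$. This is a nonzero $G$-invariant vector space of vector fields.

Evaluating $V$ at $k$-tuples gives subspaces $V(p)\subseteq\mathrm T_pX^{(k)}$. They form a $G$-invariant family, which is $\overline G$-invariant by continuity. So they have constant dimension and form a smooth distribution. Differentiating $(g_t)_*\xi(p)\in V(p)$, for $\xi\in V$, shows that it is involutive. We obtain a $\overline G$-invariant foliation of $X^{(k)}$, and smooth paths in $G$ move tuples inside their leaves.

Since $G$ is transitive, a generic element of $V$ vanishes at no entry of a given tuple $p$. Therefore the leaf of $p$ contains a tuple disjoint from $p$. As $\overline G$ is $2k$-transitive, this leaf contains all tuples disjoint from $p$. Hence $V(p)=\mathrm T_pX^{(k)}$. By the inverse function theorem the $G$-orbits in $X^{(k)}$ are open, so $G$ is $k$-transitive.
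\end{proof}

\begin{Prop}
A subgroup $G\leq\Diff(\mathbb S^n)$, $n\geq2$, which contains the orientation preserving M\"obius group and a nonconformal map is highly transitive.
\end{Prop}
\begin{proof}
A Tits group containing $G$ would be 3-transitive. By the list and a comparison of dimensions, its identity component would be the given M\"obius group. It would then preserve the only conformal structure invariant under this group, which $G$ does not. So Theorem C applies.
\end{proof}

\end{document}
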